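\documentclass[12pt,a4paper]{amsart}
\usepackage[left=3cm,top=3.5cm,right=3cm]{geometry}
\usepackage{amssymb,parskip,cite,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Lifshitz tail on the Bethe lattice]{The Lifshitz tail of the Anderson model on the Bethe lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for the Anderson model on the $(q+1)$-regular tree, the logarithm of the integrated density of states at distance $\delta$ from the bottom of the spectrum is asymptotic to $-\Psi(R)q^R$, where $R=\pi q^{1/4}/\sqrt\delta$ and $\Psi$ is positive, continuous and periodic. This proves a conjecture of Bapst and Semerjian in a sharper form. The proof locates the first eigenvalue of large finite trees to order $R^{-3}$. We also obtain further terms in the expansion of the return probability of the lamplighter walk on the tree.
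\end{abstract}

\maketitle

\section{Introduction}

The Lifshitz tail of a random operator is the decay of its integrated density of states at the edge of the spectrum. Here the underlying graph is the Bethe lattice $\T$, the tree in which every vertex has $q+1\ge3$ neighbors, and the operator is
\[
(H\psi)(x)=V_x\psi(x)-\sum_{y\sim x}a_{xy}\psi(y).
\]
The potentials $V_x\in[0,\infty]$ and the edge weights $a_{xy}\in[0,1]$ form two independent i.i.d.\ families. Vertices with $V_x=\infty$ are deleted, and spectral projections are extended by zero to them. We have $H\ge-2\sqrt q$, and the integrated density of states is
\[
N(E)=\EE\langle\delta_o,\mathbf 1_{(-\infty,E]}(H)\delta_o\rangle,
\]
where $o$ is any vertex. Throughout, we assume that for some $0<\alpha<1/3$ and all small $\eta>0$,
\begin{equation}\label{hyp}
\PP(V=0)\,\PP(a=1)<1,\qquad
\PP(V\le\eta)\,\PP(a\ge1-\eta)\ge\exp\big(-e^{\eta^{-\alpha}}\big).
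\end{equation}
This covers the Anderson model ($a=1$) with uniform or Bernoulli potentials, the corresponding random hopping models ($V=0$), and site and bond percolation.

In $\mathbb R^d$ and $\mathbb Z^d$, the tail predicted by Lifshitz \cite{Lif} is well understood, and the leading term of $\log N$ is known for large classes of potentials \cite{DV,BK}. Sznitman \cite{Szn} studied Poisson obstacles in hyperbolic space. On the tree, the boundary of a set is comparable to its volume, and the usual bracketing arguments break down. Biroli, Semerjian and Tarzia \cite{BST} predicted a doubly exponential tail. Bapst and Semerjian \cite{BS} bounded the moments of the density of states from below, for both types of disorder, and conjectured that the resulting rate is the true one:
\begin{equation}\label{conj}
\lim_{\delta\downarrow0}\sqrt\delta\,\log\big|\log N(-2\sqrt q+\delta)\big|=\pi q^{1/4}\log q .
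\end{equation}
Hoecker-Escuti and Schumacher \cite{HS} proved that the tail of the Anderson model is doubly exponential and that $1/2$ is the correct power of $\delta$, without identifying the constant. We prove \eqref{conj}, and in fact remove one logarithm from it.

\begin{theorem}\label{thm-ids}
Assume \eqref{hyp}. There is a continuous function $\Psi:\mathbb R\to(0,\infty)$ of period $1$, depending on $q$ and on the laws of $V$ and $a$, such that, as $\delta\downarrow0$,
\[
-\log N(-2\sqrt q+\delta)=\big(\Psi(R)+o(1)\big)\,q^{R},\qquad R=\frac{\pi q^{1/4}}{\sqrt\delta}.
\]
In particular, \eqref{conj} holds.
\end{theorem}

We deduce this from a large deviation estimate for finite trees. Let $T_k\subset\T$ be a rooted tree with $k$ generations, in which each vertex outside the last generation has $q$ children. For a finite set $B$, let $\lambda_1(B)$ be the first eigenvalue of $H$ on $B$ with Dirichlet boundary conditions, and put
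\[
E_R=-2\sqrt q\cos\frac\pi R,\qquad Q_k(R)=\PP\big(\lambda_1(T_k)\le E_R\big).
\]

\begin{theorem}\label{thm-tree}
Assume \eqref{hyp}. With the same function $\Psi$, as $R\to\infty$,
\[
-\log Q_k(R)=\big(\Psi(R)+o(1)\big)\,q^R,
\]
uniformly for $2R\le k\le3R^2$.
\end{theorem}

The order $q^R$ is the same for all laws satisfying \eqref{hyp}. This differs from $\mathbb Z^d$, where a uniformly distributed potential produces an extra logarithmic factor. We characterize $\Psi$ by a variational problem, but we have no closed formula for it. It need not be constant, see Proposition~\ref{prop-osc}, so $q^{-R}\log N$ has no limit in general. We expect a similar theorem, with a constant in place of $\Psi$, for Poisson obstacles in hyperbolic space, but do not prove this here.

The sharpest related result that we know of is due to An and Pan \cite{AP}. They found the leading correction to the exponential decay of the return probability of the lamplighter walk on $\T$, which amounts to a Laplace transform version of \eqref{conj} for site percolation with parameter $1/2$. Theorem~\ref{thm-ids} gives the expansion of the logarithm of this probability up to $o(n/\log^3n)$, see Proposition~\ref{prop-lamp}.

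Our starting point is an idea that Nguyen, Stancu and Wei \cite{NSW} used for the fundamental gap of large balls in hyperbolic space; see \cite{DENW,Park} for recent developments. After the radial equation is put in Schr\"odinger form, the first eigenfunction is close to $\sin(\pi t/R)$. A potential at distance $t$ from an endpoint therefore enters the eigenvalue with weight $t^2/R^3$. If it is integrable against $t^2$, it has the same effect as a bounded change of the radius. In \cite{NSW} this potential is the angular term near the center of the ball. We apply the idea at the other endpoint, where almost all the vertices of a tree lie, and we measure the disorder by the change of radius that it causes. See Sections 2, 3.

To prove Theorem~\ref{thm-tree}, we must also rule out every configuration that might be cheaper than a nearly empty ball. A concavity property of the cotangent reduces this to an optimization over harmonic means, see Section 4. Theorem~\ref{thm-ids} then follows by localization, see Section 5.

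\section{Basic Facts on Eigenvalues of Finite Trees}

Here we put the eigenvalue equation in Schr\"odinger form and use its solutions as a coordinate for the Riccati recursion on the tree. The recursion itself is classical \cite{AAT}.

\subsection{The tree without disorder}

Suppose that $V=0$ and $a=1$. For a function equal to $q^{-j/2}\bar\psi(j)$ on the $j$-th generation of $T_k$, the eigenvalue equation reads
\[
-\sqrt q\,\big(\bar\psi(j-1)+\bar\psi(j+1)\big)=\lambda\bar\psi(j),\qquad\bar\psi(0)=\bar\psi(k+1)=0.
\]
The positive solution is $\sin\frac{\pi j}{k+1}$, so $\lambda_1(T_k)=E_{k+1}$. For fixed $\eps\neq0$,
\begin{equation}\label{cubic}
E_R-E_{R+\eps}\sim\frac{2\sqrt q\,\pi^2\eps}{R^3}\qquad\text{as }R\to\infty.
\end{equation}

We write $\theta=\pi/R$ and assume $0\le\theta\le1$, with $R=\infty$ when $\theta=0$. For $0\le t<R-1$, set
\[
\gamma_\theta(t)=\frac{\sin t\theta}{\sin(t+1)\theta}=\cos\theta-\sin\theta\cot(t+1)\theta,\qquad\gamma_0(t)=\frac t{t+1}.
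\]
For $\theta>0$ we also set $\gamma_\theta(R-1)=\infty$. Then $\gamma_\theta$ is an increasing bijection from $[0,R-1]$ onto $[0,\infty]$, with $\gamma_\theta(\frac{R-1}2)=1$ and $\gamma_\theta(R-2)=2\cos\theta$. For all $\theta\in[0,1]$ and $0\le t\le R-2$,
\begin{equation}\label{gamma}
\gamma_\theta(t+1)=\frac1{2\cos\theta-\gamma_\theta(t)},\qquad
\gamma_\theta'(t)\ge\frac1{2(t+1)^2}.
\end{equation}
The inequality follows from $\gamma_\theta'(t)=\theta\sin\theta/\sin^2(t+1)\theta$ and $|\sin x|\le|x|$.

\subsection{The effective height}

Let $v_x=V_x/\sqrt q$. Attach to each leaf of $T_k$ a set of $q$ auxiliary children with $g=0$, and regard $T_0$ as one auxiliary vertex. Working towards the root, define
\begin{equation}\label{rec}
g_x=\frac1{2\cos\theta+v_x-\bar g_x},\qquad\bar g_x=\frac1q\sum_ya_{xy}^2g_y,
\end{equation}
where $y$ runs over the children of $x$. We set $g_x=\infty$ if some $g_y=\infty$ or if the denominator is not positive. Let $g^{(k)}_\theta$ be the value at the root. It is nondecreasing in $k$ and in $\theta$.

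The denominators in \eqref{rec} are the pivots of Gaussian elimination for the matrix $(H-E_R)/\sqrt q$ on $T_k$. Hence
\begin{equation}\label{pivot}
\lambda_1(T_k)\le E_R\quad\Longleftrightarrow\quad g_\theta^{(k)}=\infty .
\end{equation}

\begin{definition}
The \emph{effective height} of $x$ is $t_x=\gamma_\theta^{-1}(g_x)$. For $\theta>0$, its \emph{margin} is $s_x=R-1-t_x$.
\end{definition}

Without disorder, the root of $T_k$ has effective height $k$ as long as $k\le R-1$. In general we put
\[
I_\theta^k(t)=-\log\PP\big(g_\theta^{(k)}\ge\gamma_\theta(t)\big),\qquad\text{so that}\qquad-\log Q_k(R)=I_\theta^k(R-1).
\]

For $\mathbf s=(s_1,\dots,s_q)\in[0,\infty)^q$, let $h(\mathbf s)=q/\sum s_i^{-1}$ be the harmonic mean, equal to $0$ if some $s_i=0$. Let $M(\mathbf s)=(h(\mathbf s)-1)_+$.

\begin{lemma}\label{lem-harm}
Let $\theta>0$. If the children of $x$ have margins $\mathbf s$, then $s_x\ge M(\mathbf s)$.
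\end{lemma}

\begin{proof}
We may assume that $h=h(\mathbf s)>1$. In terms of the margin, $g=\cos\theta+\sin\theta\cot(s\theta)$. For $0<z<\pi$ we have $\cot z=z^{-1}-\sum_{j\ge1}c_jz^{2j-1}$ with $c_j>0$, so $g$ is a concave function of $1/s$. By Jensen's inequality, $\bar g_x\le\gamma_\theta(R-1-h)$. Then \eqref{gamma} gives $g_x\le\gamma_\theta(R-h)$, that is, $s_x\ge h-1$.
\end{proof}

For an estimate in the other direction, call $x$ \emph{$\eta$-clean} if $v_x\le\eta$ and $a_{xy}^2\ge1-\eta$ for all its children $y$. This event is independent of the values $g_y$ at the children. By \eqref{hyp}, for small $\eta$,
\begin{equation}\label{clean}
-\log\PP(x\text{ is $\eta$-clean})\le q\exp\big((2/\eta)^\alpha\big).
\end{equation}
The next lemma is the counterpart of \cite[Proposition 3.1]{NSW}: disorder of size $\eta$ at height $t$ changes the effective height by $O(t^2\eta)$.

\begin{lemma}\label{lem-grow}
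For every $\eps\in(0,1)$ there is $t_0$ with the following property. If $\theta\in[0,1]$, $t\ge t_0$, and $j,k\ge0$ are integers with $t+j\le R-1$, then
\[
I_\theta^{k+j}(t+j-\eps)\le q^j\big(I_\theta^k(t)+\eps q^t\big).
\]
\end{lemma}

\begin{proof}
Fix $b$ with $3<b<1/\alpha$. Put $\eta_i=(t+i)^{-b}$, $u_0=t$ and $u_i=u_{i-1}+1-6(t+i)^{2-b}$. If $t_0$ is large, then $t+i-\eps\le u_i\le t+i$ for all $i$.

Let $1\le i\le j$. Suppose that $x$ is $\eta_i$-clean and that all its children have effective height at least $u_{i-1}$. Since $\gamma_\theta(u_{i-1})\le2$, we find from \eqref{gamma} that
\[
\bar g_x-v_x\ge\gamma_\theta(u_{i-1})-3\eta_i\ge\gamma_\theta(u_i-1),
\]
and so $t_x\ge u_i$. Independence and \eqref{clean} give
\[
I_\theta^{k+i}(u_i)\le q\,I_\theta^{k+i-1}(u_{i-1})+q\exp\big(2^\alpha(t+i)^{b\alpha}\big).
\]
As $b\alpha<1$, we have $\sum_{i\ge1}q^{1-i}\exp(2^\alpha(t+i)^{b\alpha})\le\eps q^t$ for large $t$. The lemma follows by iteration.
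\end{proof}

Both of our upper bounds on probabilities use the following elementary fact.

\begin{lemma}\label{lem-exp}
There is a constant $C_q$ with the following property. If $X_1,\dots,X_q$ are independent, take values in $[-\infty,\infty)$, and satisfy $\PP(X_i\ge z)\le e^{-z}$ for $z\ge0$, then
\[
\PP\Big(\sum X_i\ge z+q\log(1+z)+C_q\Big)\le e^{-z}\qquad\text{for }z\ge0.
\]
\end{lemma}

\begin{proof}
The sum is stochastically dominated by a sum of $q$ independent exponential variables, so $\PP(\sum X_i\ge y)\le(1+y)^{q-1}e^{-y}$ for $y\ge0$. For $y=z+q\log(1+z)+C$ we have $1+y\le(1+q+C)(1+z)$. It suffices to choose $C$ with $(1+q+C)^{q-1}\le e^C$.
\end{proof}

\section{The Effective Height at the Bottom of the Spectrum}

In this section $\theta=0$, so that $g_0^{(k)}\le\gamma_0(k)<1$. Let
\[
I(t)=\lim_{k\to\infty}I_0^k(t)=\inf_kI_0^k(t).
\]
This is a nondecreasing function with $I(0)=0$. It is finite: if $k>t$ and $\eta$ is small, then $g_0^{(k)}\ge\gamma_0(t)$ whenever all vertices of $T_k$ are $\eta$-clean.

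\begin{prop}\label{prop-J}
There is a continuous nondecreasing function $J:\mathbb R\to(0,\infty)$ such that $J(t+1)=qJ(t)$ and $I(t)/J(t)\to1$ as $t\to\infty$.
\end{prop}

\begin{proof}
First we show that $I(t)\to\infty$. The increasing limit $g^*=\lim_k g_0^{(k)}\le1$ satisfies \eqref{rec}. It equals $1$ at a vertex only if $v_x=0$ and $a_{xy}=g^*_y=1$ for all children $y$. Thus $p=\PP(g^*=1)$ satisfies $p\le\PP(V=0)\PP(a=1)^qp^q$. By \eqref{hyp}, $p=0$, and so $I(t)\to\infty$.

Next we show that $\liminf q^{-t}I(t)>0$. We use the variable $\tau=t+1=1/(1-g)$. Choose $K$ so large that
\begin{equation}\label{K}
\tfrac34K+(\sqrt q-1)\sqrt z-2q\ge q\log(1+K+2z)+C_q\qquad\text{for all }z\ge0 .
\end{equation}
Choose $\tau_0\ge1$ with $I(\tau_0-1)\ge K$, and set
\[
\phi(\tau)=K\Big(1-\frac{\tau_0}\tau\Big)+z+\sqrt z-2,\qquad z=q^{\tau-8\tau_0-1}.
\]
Since $1/\tau$ is affine in $g$ and $\tau$ is convex in $g$, the function $\phi$ is convex and strictly increasing in $g$. We claim that
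\begin{equation}\label{apriori}
I_0^k(\tau-1)\ge\phi(\tau)\qquad\text{for all }k\ge0,\ \tau\ge1 .
\end{equation}
For $\tau\le8\tau_0+1$ we have $z\le1$. Then $\phi(\tau)\le0$ if $\tau\le\tau_0$, and $\phi(\tau)\le K$ otherwise, so \eqref{apriori} holds.

For $\tau>8\tau_0+1$ we use induction on $k$, the case $k=0$ being trivial. If the root $x$ has $\tau_x\ge\tau$, then $\frac1q\sum g_y\ge\gamma_0(\tau-2)$. By convexity,
\[
\sum_y\phi(\tau_y)\ge q\phi(\tau-1)\ge\phi(\tau)+\tfrac34K+(\sqrt q-1)\sqrt z-2q .
\]
Here $0\le\phi(\tau)\le K+2z$. By the induction hypothesis, Lemma~\ref{lem-exp} applies to the variables $\phi(\tau_y)$, and with \eqref{K} it gives \eqref{apriori}.

Now let $\underline J(t)$ and $\overline J(t)$ be the lower and upper limits of $q^{-n}I(t+n)$ as the integer $n$ tends to infinity. Both are nondecreasing, and both are multiplied by $q$ when $t$ increases by $1$. They are positive by \eqref{apriori}. Apply Lemma~\ref{lem-grow} at $t+n$, and let $k\to\infty$ and then $j\to\infty$. This gives
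\[
\overline J(t-\eps)\le q^{-n}I(t+n)+\eps q^t\qquad\text{for all large }n .
\]
Therefore $\overline J$ is finite and $\overline J(t-)\le\underline J(t)$.

It remains to prove that $\overline J$ is continuous. Suppose that $x$ is $n^{-3}$-clean, that one child has effective height at least $t+n+2q\eps$, and that the others have effective height at least $t+n-\eps$. The mean of these $q$ numbers is $t+n+\eps+\eps/q$. Expanding $\gamma_0$, we get
\[
\bar g_x-v_x\ge\gamma_0(t+n+\eps)+\frac{\eps}{qn^2}-O(n^{-3}),
\]
so $t_x\ge t+n+1+\eps$ for large $n$. Since $3\alpha<1$, the right side of \eqref{clean} is $o(q^n)$ for $\eta=n^{-3}$. Hence
\[
q\overline J(t+\eps)=\overline J(t+1+\eps)\le\overline J(t+2q\eps)+(q-1)\overline J(t-\eps).
\]
Letting $\eps\to0$ yields $\overline J(t+)\le\overline J(t-)$.

Thus $\underline J=\overline J=:J$ is continuous. Monotone functions that converge to a continuous limit do so uniformly on $[0,1]$, which gives $I(t)/J(t)\to1$.
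\end{proof}

We write $\omega(\eps)=\sup_tJ(t+\eps)/J(t)$. By Proposition~\ref{prop-J}, $\omega(\eps)\to1$ as $\eps\downarrow0$.

\section{First Eigenvalue Estimates for Large Trees}

We define $\Psi$ and then prove the two halves of Theorem~\ref{thm-tree}.

\subsection{The periodic function}

\begin{definition}
For $R\in\mathbb R$, a nonincreasing function $w:[0,\infty)\to[0,\infty)$ is \emph{$R$-admissible} if, for all $s\ge0$ and $\mathbf s\in[0,\infty)^q$,
\begin{align}
w(s)&\le J(R-1-s),\label{adm1}\\
w(M(\mathbf s))&\le w(s_1)+\dots+w(s_q).\label{adm2}
\end{align}
We let $W_R$ be the supremum of all $R$-admissible functions, and $\Psi(R)=q^{-R}W_R(0)$.
\end{definition}

The function $W_R$ is itself $R$-admissible. One should think of $W_R(s)$ as the least cost of a vertex with margin at most $s$.

\begin{lemma}\label{lem-W}
The function $\Psi$ is positive, continuous and of period $1$. Each $W_R$ is continuous. For every $\eps>0$ there is $s_*>1/(q-1)$ such that $W_R(s_*)\ge(1-\eps)W_R(0)$ for all $R$.
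\end{lemma}

\begin{proof}
The definition gives $W_{R+1}=qW_R$ and $W_R\le W_{R+\eps}\le\omega(\eps)W_R$. So $\Psi$ is periodic and continuous.

Choose $c>0$ with $J(t)\ge cq^t$, and let $w(s)=cq^{R-1-\max(s,3)}$. This function satisfies \eqref{adm1}. If some $s_i\le3$, then $w(s_i)=\max w$ and \eqref{adm2} holds. Otherwise \eqref{adm2} follows from Jensen's inequality, because $u\mapsto q^{-1/u}$ is convex for $0<u\le\frac12\log q$, and $\frac13<\frac12\log2$. Hence $\Psi>0$.

For $\eta>0$, the function $W_R((s-\eta)_+)/\omega(\eta)$ is also $R$-admissible. Indeed, \eqref{adm1} is clear, and \eqref{adm2} is trivial if some $s_i\le\eta$. In the remaining case, it follows from the superadditivity of the harmonic mean, which gives $h(s_1-\eta,\dots,s_q-\eta)\le h(\mathbf s)-\eta$. Therefore
\begin{equation}\label{shift}
W_R((s-\eta)_+)\le\omega(\eta)W_R(s),
\end{equation}
and $W_R$ is continuous.

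Finally, let $s_2,\dots,s_q\to\infty$ in \eqref{adm2}. We get $W_R((qs-1)_+)\le W_R(s)$. If $s<1/(q-1)$, the iterates of $s\mapsto(qs-1)_+$ reach $0$, so $W_R(s)=W_R(0)$. By \eqref{shift}, we can take $s_*=1/(q-1)+\eta/2$ with $\eta$ small.
\end{proof}

\subsection{The lower bound for the probability}

\begin{prop}\label{prop-lower}
Uniformly for $k\ge2R$, we have $-\log Q_k(R)\le(\Psi(R)+o(1))q^R$.
\end{prop}

\begin{proof}
It is enough to consider a sequence $R_n\to\infty$ that converges modulo $1$ to some $r$. Put $\theta_n=\pi/R_n$ and, for $s\ge0$,
\[
w_j(s)=\limsup_{n\to\infty}q^{r-R_n}I_{\theta_n}^{\lfloor R_n\rfloor+j}(R_n-1-s),\qquad w(s)=\lim_{j\to\infty}w_j(s).
\]
These quantities are nonincreasing in $j$ and in $s$. We must show that $w(0)\le W_r(0)$.

We first prove that $w(s)\le J(r-1-s)$ for $s>0$. Let $0<\eps<\min(1,s/2)$. Choose a large $t\ge t_0$ congruent to $r-1-s+2\eps$ modulo $1$, and then $k_0$, so that
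\[
I_0^{k_0}(t+\eps)\le(1+\eps)J(t+\eps).
\]
For large $n$ we have $\gamma_{\theta_n}(t)\le\gamma_0(t+\eps)$, and $g_{\theta_n}^{(k_0)}\ge g_0^{(k_0)}$. Hence $I_{\theta_n}^{k_0}(t)\le(1+\eps)J(t+\eps)$. Apply Lemma~\ref{lem-grow} with integers $j_n$ such that $t+j_n-(R_n-1-s)\to2\eps$. We obtain
\[
w_{k_0}(s)\le(1+\eps)J(r-1-s+3\eps)+\eps q^{r-1-s+2\eps},
\]
and the assertion follows as $\eps\to0$.

Now fix $s_1,\dots,s_q>0$, and note that $\gamma_{\theta_n}(R_n-1-s)\to1+1/s$ for $s>0$. Suppose that $x$ is $\eta$-clean and that its children have margins at most $s_1,\dots,s_q$. Then either $g_x=\infty$, or the denominator in \eqref{rec} is at most
\[
1-\frac1{h(\mathbf s)}+O(\eta)+o(1).
\]
Take $\eta$ small and fixed, and $n$ large. If $s>M(\mathbf s)$, it follows that $s_x\le s$. If $h(\mathbf s)<1$, it follows that $s_x=0$. Being $\eta$-clean has a fixed positive probability, so by independence
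\begin{equation}\label{bell}
w(s)\le\sum w(s_i)\qquad\text{if }s>M(\mathbf s),\text{ or if }s=0\text{ and }h(\mathbf s)<1 .
\end{equation}

Since $M$ is continuous, the first case of \eqref{bell} shows that the right limit $s\mapsto w(s+)$ satisfies \eqref{adm2}. It is therefore $r$-admissible, and $w(s)\le W_r(0)$ for all $s>0$. In the second case of \eqref{bell}, take $s_1<1/q$ and let $s_2,\dots,s_q\to\infty$. This gives $w(0)\le w(s_1)\le W_r(0)$.
\end{proof}

\subsection{The upper bound for the probability}

We need some room in \eqref{adm2} to absorb the logarithm in Lemma~\ref{lem-exp}.

\begin{lemma}\label{lem-slack}
For every $s_*>1/(q-1)$ there are $\beta\in(0,\log q)$ and $\sigma>0$ such that
\[
\sum e^{-\beta s_i}\ge(1+\sigma)e^{-\beta M(\mathbf s)}\qquad\text{whenever all }s_i\ge s_* .
\]
\end{lemma}

\begin{proof}
Assume that $s_1\le\dots\le s_q$. Choose $D,d>0$ with $(q-1)s_*D/(qs_*+D)\ge1+d$. If $s_2\ge s_1+D$, then
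\[
h(\mathbf s)\ge s_1+\frac{(q-1)s_1D}{qs_1+D}\ge s_1+1+d,
\]
and the first term of the sum is at least $e^{\beta d}e^{-\beta M(\mathbf s)}$. Otherwise we use $M(\mathbf s)\ge s_1-1$, and the first two terms add up to at least $(1+e^{-\beta D})e^{-\beta}e^{-\beta M(\mathbf s)}$. It suffices to take $\beta$ small.
\end{proof}

\begin{prop}\label{prop-upper}
Uniformly for $k\le3R^2$, we have $-\log Q_k(R)\ge(\Psi(R)-o(1))q^R$.
\end{prop}

\begin{proof}
Fix $\eps\in(0,1)$. Take $s_*$ from Lemma~\ref{lem-W}, take $\beta,\sigma$ from Lemma~\ref{lem-slack}, and choose $\eps'>0$ with $(1-\eps)\omega(\eps')<1$. By Proposition~\ref{prop-J}, there is $K>0$ such that
\begin{equation}\label{K2}
(1-\eps)J(t)+e^{\beta t}-K\le I((t-\eps')_+)-1\qquad\text{for all }t\ge0 .
\end{equation}
Next choose $m$ such that, for all $t\ge m$, we have $e^{\beta t}\ge K$ and
\begin{equation}\label{m}
\sigma e^{\beta t}-(q-1)K\ge q\log\big(1+J(t)+e^{\beta t}\big)+C_q .
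\end{equation}
None of these constants depends on $R$. For $0\le t\le R-1$, define
\[
\Phi(t)=(1-\eps)W_R(R-1-t)+e^{\beta t}-K .
\]
This function is continuous and strictly increasing. By \eqref{adm1}, it is bounded above by the left side of \eqref{K2}. In particular, $\Phi(0)<0$.

Call a vertex \emph{safe} if it and all its descendants have margin greater than $s_*$. We claim that, for large $R$ and all $k\le3R^2$, the root $x$ of $T_k$ satisfies
\begin{equation}\label{claim}
\PP(x\text{ is safe},\ t_x\ge t)\le e^{-\Phi(t)}\qquad\text{for }0\le t\le R-1 .
\end{equation}
This is clear for $k=0$. Assume that it holds for all trees with fewer than $k$ generations.

\emph{Case $t\ge m$.} Suppose that the children $y$ of $x$ are safe, with margins $\mathbf s$, and that $t_x\ge t$. Lemma~\ref{lem-harm} gives $M(\mathbf s)\le R-1-t$. By \eqref{adm2} and Lemma~\ref{lem-slack},
\[
\sum_y\Phi(t_y)\ge\Phi(t)+\sigma e^{\beta t}-(q-1)K .
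\]
Let $X_y=\Phi(t_y)$ if $y$ is safe and $X_y=-\infty$ otherwise. By the induction hypothesis, Lemma~\ref{lem-exp} applies to these variables. As $0\le\Phi(t)\le J(t)+e^{\beta t}$, we get from \eqref{m} that
\begin{equation}\label{step}
\PP(\text{all children of $x$ are safe},\ t_x\ge t)\le e^{-\Phi(t)}\qquad\text{for }m\le t\le R-1 .
\end{equation}
This implies \eqref{claim} for $t\ge m$.

\emph{Case $t<m$.} We compare with the solution $g^0$ of \eqref{rec} for $\theta=0$. Consider the truncated recursion
\[
\hat g_x=\frac1{\max\big\{1,\ 2\cos\theta+v_x-\frac1q\sum_ya_{xy}^2\hat g_y\big\}},
\]
with value $0$ at the auxiliary vertices. We have $g^0_x\le\hat g_x\le1$ and $g_x^0\le1/(1+v_x)$. Subtracting reciprocals gives
\[
\hat g_x-g_x^0\le\frac1{1+v_x}\Big(\theta^2+\frac1q\sum_ya_{xy}^2(\hat g_y-g_y^0)\Big).
\]
By \eqref{hyp}, $\kappa=\EE(1+v)^{-1}\,\EE a^2<1$. Hence $\EE(\hat g_x-g_x^0)\le\theta^2/(1-\kappa)$ at every vertex, and $\PP(\hat g_x-g_x^0\ge\theta)\le\theta/(1-\kappa)$. For large $R$ we have $\gamma_\theta(t)-\theta\ge\gamma_0(t-\eps')$ whenever $\eps'\le t\le m$. Therefore
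\[
\PP\big(\hat g_x\ge\gamma_\theta(t)\big)\le e^{-I((t-\eps')_+)}+\frac{\theta}{1-\kappa}\qquad\text{for }0\le t\le m .
\]

If no proper descendant $y$ of $x$ has $g_y>1$, then $\hat g_x=\min(1,g_x)$. By the induction hypothesis, the probability that some safe proper descendant has $g_y>1$ is at most
\[
q^ke^{-\Phi((R-1)/2)}\le q^{3R^2}\exp\big(K-e^{\beta(R-1)/2}\big).
\]
So the left side of \eqref{claim} is at most $e^{-I((t-\eps')_+)}+o(1)$, where the error is uniform in $t$ and $k$. Since $I(m)<\infty$, for large $R$ this is at most $e^{1-I((t-\eps')_+)}$. Now \eqref{K2} gives \eqref{claim}.

To conclude, suppose that $\lambda_1(T_k)\le E_R$. By \eqref{pivot}, the root is not safe. Then some vertex has margin at most $s_*$, while all its children are safe. There are at most $q^k$ vertices, so \eqref{step} and Lemma~\ref{lem-W} yield
\[
Q_k(R)\le q^ke^{-\Phi(R-1-s_*)}\le q^{3R^2}e^K\exp\big(-(1-\eps)^2\Psi(R)q^R\big).
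\]
As $\eps$ is arbitrary, the proposition follows.
\end{proof}

Propositions~\ref{prop-lower} and~\ref{prop-upper} together give Theorem~\ref{thm-tree}.

\section{The Density of States on $\T$}

We pass from finite trees to $\T$ with two standard tools, the IMS localization formula \cite{CFKS} and the trace on equivariant random operators \cite{AL}. What we need from them is proved below.

\begin{lemma}\label{lem-ids}
Fix $\eps>0$, and let $L=\lceil R^2\rceil$ and $k=2L+1$. For large $R$,
\[
\eps R^{-1}q^{-k}\,Q_k(R+\eps)\le N(E_R)\le3q^L\,Q_k(R-\eps).
\]
\end{lemma}

\begin{proof}
Let $P=\mathbf 1_{(-\infty,E_R]}(H)$. If $\lambda_1(T_k)\le E_{R+\eps}$, let $\psi$ be a normalized first eigenfunction on $T_k$, extended by zero. Then
\[
E_{R+\eps}\ge\langle\psi,H\psi\rangle\ge-2\sqrt q\,\|P\psi\|^2+E_R\big(1-\|P\psi\|^2\big).
\]
With \eqref{cubic}, this gives
\[
\sum_{x\in T_k}\langle\delta_x,P\delta_x\rangle\ge\|P\psi\|^2\ge\frac{E_R-E_{R+\eps}}{E_R+2\sqrt q}\ge\frac\eps R .
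\]
Taking expectations proves the first inequality.

For the second, call $x$ \emph{bad} if the ball $B(x,L)$ has $\lambda_1\le E_{R-\eps}$. Let $S$ be the union of the balls $B(x,L)$ with bad centers. Each ball has at most $3q^L$ vertices and lies in a copy of $T_k$. Hence
\begin{equation}\label{S}
\PP(o\in S)\le3q^LQ_k(R-\eps).
\end{equation}

Fix a level function $\ell:\T\to\mathbb Z$ such that every vertex $x$ has one neighbor at level $\ell(x)-1$ and $q$ neighbors at level $\ell(x)+1$. Let $\chi(i)=\sqrt{2/(L+1)}\,\sin\frac{\pi i}{L+1}$ for $1\le i\le L$, and $\chi(i)=0$ otherwise. Put $\chi_j(x)=\chi(\ell(x)-j)$. Then $\sum_j\chi_j^2=1$, and $\sum_j\chi_j(x)\chi_j(y)=\cos\frac\pi{L+1}$ whenever $x\sim y$. The off-diagonal part of $H$ has norm at most $2\sqrt q$, so for $\psi$ in the form domain,
\[
\langle\psi,H\psi\rangle\ge\sum_j\langle\chi_j\psi,H\chi_j\psi\rangle-\frac{\sqrt q\,\pi^2}{L^2}\|\psi\|^2 .
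\]
Each connected component of the support of $\chi_j$ lies in a ball of radius $L$. If $\psi$ vanishes on $S$, it vanishes on those balls whose centers are bad. For such $\psi\neq0$ and large $R$, it follows from \eqref{cubic} that
\[
\langle\psi,H\psi\rangle\ge\Big(E_{R-\eps}-\frac{\sqrt q\,\pi^2}{R^4}\Big)\|\psi\|^2>E_R\|\psi\|^2 .
\]
Thus multiplication by $\mathbf 1_S$ is injective on the range of $P$.

Let $U$ be the partial isometry in the polar decomposition of $\mathbf 1_SP$. Then $U^*U=P$ and $UU^*\le\mathbf 1_S$. The random operator $U$ is equivariant under the automorphisms of $\T$, and any two vertices are exchanged by some automorphism. Therefore $\EE|U(x,o)|^2=\EE|U(o,x)|^2$, and
\[
N(E_R)=\sum_x\EE|U(x,o)|^2=\sum_x\EE|U(o,x)|^2\le\PP(o\in S).
\]
Together with \eqref{S}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-ids}]
The prefactors in Lemma~\ref{lem-ids} are $e^{O(R^2)}$. Apply Theorem~\ref{thm-tree} at $R\pm\eps$, and let $\eps\to0$ using the uniform continuity of $\Psi$. We obtain
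\begin{equation}\label{final}
-\log N(E_R)=\big(\Psi(R)+o(1)\big)q^R .
\end{equation}
If $E_R=-2\sqrt q+\delta$, then $\pi q^{1/4}/\sqrt\delta=R+O(1/R)$. Using the uniform continuity of $\Psi$ once more completes the proof.
\end{proof}

\appendix
\section{Oscillation of the Tail and Return Probabilities}

We close with two observations on site percolation, where $a=1$, and a vertex is open ($V=0$) with probability $p$ and closed ($V=\infty$) otherwise.

\subsection{The function $\Psi$ need not be constant}

\begin{prop}\label{prop-osc}
For site percolation with $q\ge121$ and $0<p\le(eq)^{-2}$, we have $\Psi(1/2)>\Psi(0)$.
\end{prop}

\begin{proof}
If all vertices of $T_n$ are open, then $\lambda_1(T_n)=E_{n+1}$. Theorem~\ref{thm-tree} with $R=n+1$ therefore gives $\Psi(0)\le|\log p|/(q(q-1))$.

Now let $R=n+\frac32$. Put $b_j=j+\frac12$ and $s_c=3/(q-3)$. For integers $j\ge0$, define
\[
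w(s)=q^{n-j-1}\Big(1+(q-1)\frac{b_j(b_{j+1}-s)}s\Big)\qquad\text{for }b_j\le s\le b_{j+1}.
\]
Use the formula with $j=0$ also on $[s_c,\frac12]$, and let $w=w(s_c)$ on $[0,s_c]$. Then
\[
w(R-1)=1,\qquad w(0)=q^n\Big(1+\frac{(q-1)(q-9)}{4q}\Big)\ge\frac{q^{n+1}}5 .
\]
For $s\ge s_c$, the function $w$ is piecewise affine in $1/s$, with slopes $(q-1)q^{n-j-1}b_jb_{j+1}$. These decrease with $j$, so $w$ is convex in $1/s$. Moreover, $qw(s+1)\ge w(s)$ for $s\ge s_c$. On $[b_j,b_{j+1}]$ this follows from $(b_j+1)/(s+1)\ge b_j/s$, and on $[s_c,\frac12]$ it follows from $qs\ge3(1+s)$. Hence $w$ satisfies \eqref{adm2}: this is trivial if some $s_i\le s_c$, and follows from Jensen's inequality otherwise.

Let $n_x$ be the size of the open cluster of $x$ in the subtree rooted at $x$, with $n_x=0$ for closed and auxiliary vertices. Put $Z_x=1+(q-1)n_x$. Then $Z_x=\sum_yZ_y$ for open $x$. By Lemma~\ref{lem-harm} and induction, $Z_x\ge w(s_x)$ whenever all children of $x$ have finite $g$.

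If $\lambda_1(T_k)\le E_R$, some such vertex has $s_x=0$. It is then the root of an open subtree with $\nu=\lceil q^n/5\rceil$ vertices. There are at most $\binom{q\nu}{\nu}\le(eq)^\nu$ subtrees of this size with a given root, so $Q_k(R)\le q^k(eqp)^\nu\le q^kp^{\nu/2}$. Theorem~\ref{thm-tree} gives $\Psi(1/2)\ge|\log p|\,q^{-3/2}/10$. This exceeds the bound for $\Psi(0)$ when $q\ge121$.
\end{proof}

\subsection{The lamplighter walk}

Place a lamp with two states at each vertex of $\T$. At each step, a walker randomizes the lamp at its position, moves to a uniformly chosen neighbor, and randomizes the lamp there. Let $p_{2n}$ be the probability that the walker and all the lamps are in their initial state after $2n$ steps, and let $\rho=2\sqrt q/(q+1)$.

\begin{prop}\label{prop-lamp}
Let $\Psi$ correspond to site percolation with $p=1/2$. Define $r=r(n)$ by $r^3q^r=n$, and put $\Upsilon(r)=\min_{u\in\mathbb R}\{\Psi(r+u)q^u-2\pi^2u\}$. Then
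\[
\log p_{2n}=2n\log\rho-\frac{\pi^2n}{r^2}-\big(\Upsilon(r)+o(1)\big)\frac n{r^3}.
\]
In particular,
\[
\log p_{2n}=2n\log\rho-\frac{\pi^2(\log q)^2\,n}{(\log n)^2}\Big(1+\frac{6\log\log n}{\log n}+O\Big(\frac1{\log n}\Big)\Big).
\]
\end{prop}

The first correction, of order $n/(\log n)^2$, is the one found in \cite{AP}.

\begin{proof}
Given a closed path of the walker, the lamps are restored with probability $2^{-m}$, where $m$ is the number of vertices visited. This is also the probability that the path is open. Hence $p_{2n}=(q+1)^{-2n}\int E^{2n}\,dN(E)$, as observed in \cite{LNW}. Since $\T$ is bipartite, the measure $dN$ is symmetric. So
\[
\rho^{-2n}p_{2n}=2\int_{E<0}\Big(\frac E{2\sqrt q}\Big)^{2n}dN(E).
\]
Write $E=E_{r+u}$ and $\Lambda=q^r=n/r^3$. The integrand is $\cos^{2n}\frac\pi{r+u}$. It is at most $\exp(-\pi^2n/r^2+2\pi^2u\Lambda)$, and for bounded $u$ it equals this bound up to a factor $e^{o(\Lambda)}$.

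For the lower bound, restrict the integral to $E\le E_{r+u}$, where $u$ is a minimizer in $\Upsilon(r)$, and use \eqref{final}. These minimizers are bounded uniformly in $r$.

For the upper bound, fix a large $A$ and a small $\eps$. The range $u\le-A$ contributes at most $\exp(-\pi^2n/r^2-2\pi^2A\Lambda)$. For $u_j=-A+j\eps$ with $j\ge0$, the range $u_j\le u\le u_{j+1}$ contributes, by \eqref{final}, at most
\[
\exp\Big(-\frac{\pi^2n}{r^2}-\big[(1-o(1))\Psi(r+u_j)q^{u_j}-2\pi^2u_j-2\pi^2\eps\big]\Lambda\Big),
\]
uniformly in $j$. Summing over $j$ and letting $\eps\to0$ proves the first formula. The second follows from $r\log q=\log n-3\log\log n+O(1)$.
\end{proof}

\end{document}
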